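\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\D}{{\mathsf D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\Lie}{\pounds}
\newcommand{\app}{\mathrm{app}}
\DeclareMathOperator{\avg}{avg}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Finite time neck pinching for relativistic membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the equation for timelike minimal hypersurfaces in $\R^{1+(n+1)}$, $n\ge2$, has $C^\infty$ embedded solutions which become singular in finite time by shrinking a catenoid $\Sigma$:
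\[
M_t\approx\lambda(t)\Sigma,\qquad \lambda(t)=\exp(-t^{-\nu}),
\]
for any $\nu>0$. The solutions stay uniformly timelike, and their tangent at the singular point is a plane of multiplicity two. The catenoid may be replaced by any nondegenerate embedded minimal hypersurface with regular ends, for instance by a Costa--Hoffman--Meeks surface of arbitrary genus. To our knowledge, singularities with a minimal hypersurface as profile were previously known only for surfaces asymptotic to the Simons cone in $\R^8$.
\end{abstract}

\maketitle

\section{Introduction}

We study whether a relativistic membrane can become singular by shrinking a minimal surface to a point. Let $M_t\subset\R^{n+1}$ be a family of hypersurfaces with unit normal $\bn_t$, normal velocity $V$ and mean curvature $H$, where $\Delta_{M_t}x=H\bn_t$. The family is called a {\it membrane} if $|V|<1$ and it is formally critical for the Nambu--Goto action
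\[
\int\!\!\int_{M_t}\sqrt{1-V^2}\,dS\,dt.
\]
Writing $\partial_t^\perp$ for the derivative along the normal motion, the Euler--Lagrange equation is
\begin{equation}\label{eq:main}
\partial_t^\perp V=(1-V^2)H.
\end{equation}
It says that the timelike hypersurface swept out by the $M_t$ has zero mean curvature in Minkowski space. This is a quasilinear wave equation, invariant under time reversal and under $(t,x)\mapsto(\lambda t,\lambda x)$. Its static solutions are the minimal hypersurfaces of $\R^{n+1}$.

Small perturbations of a hyperplane are global, by Brendle \cite{Br} and Lindblad \cite{Li}. The catenoid has an unstable mode. Its stability modulo this mode has been studied in \cite{KL}, \cite{DKSW}, \cite{LOS}, among other works. Breakdown is known for closed strings \cite{NT}, \cite{JNO} and for compact axisymmetric membranes \cite{Wo}; see also the formal self-similar analysis in \cite{EH}.

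For semilinear equations, there is a well understood mechanism in which a static solution is rescaled to a point. Krieger, Schlag and Tataru \cite{KST} constructed such solutions for wave maps with a continuum of polynomial rates, and Gao and Krieger \cite{GK} obtained the full polynomial range. The closest result for \eqref{eq:main} is due to Bahouri, Marachli and Perelman \cite{BMP}. They shrink, at a polynomial rate, an $O(4)\times O(4)$-invariant minimal hypersurface of $\R^8$ which is asymptotic to the Simons cone. Minimal cones of this kind do not exist in $\R^3$. It is natural to ask whether the mechanism occurs for membranes in physical space, where the first candidate for a profile is the catenoid. For the mean curvature flow of closed embedded surfaces in $\R^3$, singularities with a multiple plane as tangent flow are excluded by the theorem of Bamler and Kleiner \cite{BK}. We show that they do occur for \eqref{eq:main}, in every dimension.

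Points of $\R^{n+1}$ are written $y=(y',y_{n+1})$.

\begin{defi}\label{defi:adm}
Let $n\ge 2$. Let $\Sigma\subset\R^{n+1}$ be a connected, nonflat, properly embedded minimal hypersurface, with unit normal $\bn$, second fundamental form $A$ and Jacobi operator $L=\Delta_\Sigma+|A|^2$. We call $\Sigma$ admissible if the following hold.

(i) Outside a compact set, $\Sigma$ is the union of graphs $y_{n+1}=\psi_j(y')$, $1\le j\le\ell$, over the complement of a ball, with
\[
\psi_j=a_j\log|y'|+c_j+\tilde\psi_j,\qquad|\partial^\alpha\tilde\psi_j|\lesssim_\alpha|y'|^{-1-|\alpha|}.
\]
Here $a_j=0$ if $n\ge3$, and the pairs $(a_j,c_j)$ increase strictly in the lexicographic order.

(ii) There is a compact, possibly trivial, group $G\subset O(n)$, acting on $y'$ and preserving $\Sigma$, such that every $G$-invariant solution of $Lz=0$ with $z=o(|y|^{1-n})$ vanishes.
\end{defi}

For $n=2$, the expansion in (i) holds after a rotation for every complete embedded minimal surface of finite total curvature \cite{Sc}.

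\begin{theorem}\label{thm:main}
Let $\Sigma$ be admissible, let $\nu>0$, and put $\lambda(t)=\exp(-t^{-\nu})$. There are $t_*>0$ and a $C^\infty$ solution $M_t$, $0<t\le t_*$, of \eqref{eq:main} with the following properties.

(a) Each $M_t$ is properly embedded and diffeomorphic to $\Sigma$. Outside a fixed ball it consists of $\ell$ static parallel hyperplanes. Moreover $|V|\le\frac12$.

(b) As $t\to0$, we have $\lambda(t)^{-1}M_t\to\Sigma$ smoothly on compact sets. In particular, the curvature blows up at $t=0$.

(c) As $t\to0$, $M_t$ converges, smoothly away from the origin, to the union of the graphs of $\ell$ functions in $C^\infty(\R^n)$. These vanish to infinite order at $x'=0$ and are strictly ordered for $x'\ne0$.

(d) As $t\to0$, $t^{-1}M_t$ converges, smoothly away from the origin, to the hyperplane $\{x_{n+1}=0\}$ with multiplicity $\ell$.
\end{theorem}

\begin{cor}\label{cor:examples}
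The theorem applies to the catenoid in $\R^{n+1}$ for every $n\ge2$, and to the Costa--Hoffman--Meeks surface of every genus in $\R^3$. There is a smooth embedded two-sphere in $\R^3$, with a smooth initial velocity, whose evolution stays embedded and uniformly timelike until it splits into two smooth spheres touching at one point.
\end{cor}

\section{Some remarks on the theorem}

The proof has the two stages of \cite{KST}, \cite{GK}, and each stage has a feature which resembles one in \cite{GK}.
\begin{itemize}
\item We first build an approximate solution. Elliptic corrections near the neck alternate with corrections which solve the flat wave equation on each sheet. In \cite{GK}, a term which is too rough for the nonlinear estimates is harmless because it is well behaved at the axis, where the singular coefficients are located. Here the difficulty is size. Near the light cone the waves which drive the collapse are much larger than $\lambda(t)$. We make the wave corrections vanish to third order at the axis, and their interaction with the neck is then perturbative.
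\item We then correct the approximate solution to an exact one. In \cite{GK}, following \cite{KS}, the terms which do not gain a derivative are built into the principal operator. Here we use the wave operator of the approximate membrane and covariant derivatives on $\lambda\Sigma$. In the higher order energy estimates, every linear term with a large coefficient then has one derivative to spare. The problem reduces to one estimate at the lowest order.
\end{itemize}

Three features differ from these works. Since $\lambda$ vanishes to infinite order, no singularity forms on the light cone, and the data are $C^\infty$. The lowest order estimate replaces the distorted Fourier transform, and uses no information about the kernel or the resonances of $L$. Finally, we compute the leading wave on each sheet explicitly, which proves embeddedness.

Several other tools are borrowed. Matched expansions in spaces of symbols, followed by energy estimates, are used by Hintz \cite{Hi} and by Kadar \cite{Ka}; the latter obtains smooth multi-bubble blow up for the semilinear wave equation in $\R^{3+1}$. Energy functionals corrected by a localized scaling field appear in \cite{RR}, \cite{Je}. The topological selection of the unstable components is as in \cite{CMM}.

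We make no claim about stability, or about profiles which violate Definition~\ref{defi:adm}(ii).

\section{Construction of an approximate membrane}

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Choose $R_0>1$ so that $\Sigma\cap\{|y'|\ge R_0\}$ consists of the graphs in Definition~\ref{defi:adm}. Extend $R=|y'|$ to a smooth $G$-invariant function with $1\le R\le R_0$ on the rest of $\Sigma$. Let $\sigma_j$ be the sign of $\bn\cdot e_{n+1}$ on the $j$-th graph, and put
\[
\zeta=1-\chi(R/R_0),\quad N=(1-\zeta)\bn+\zeta\sigma_je_{n+1},\quad\theta=N\cdot\bn>0,\quad Y=\zeta\,y'\cdot\partial_{y'}.
\]
The group $G$ preserves each graph, and hence all of these objects. We also set
\[
\kappa=\dot\lambda/\lambda=\nu t^{-1-\nu},\qquad r=\lambda R,\qquad\mu=\lambda(t+r),
\]
where $\mu$ is the value of the function $\lambda$ at $t+r$. We extend $\lambda$ by zero to $t\le0$.

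To a function $u(t,y)$ we associate
\[
\Phi_u(t,y)=\big(t,\lambda y+u(t,y)N(y)\big),\qquad\cF(u)=(1-V^2)H-\partial_t^\perp V,
\]
where $V,H$ are computed for $\Phi_u$. We write $\partial_t$ for the derivative at fixed $y$, $\nabla$ for the covariant derivative on $\Sigma$, and $D_t=\partial_t-\kappa Y$.

The {\it core} is the set $\{R\le3R_0\}$. The {\it ends} are the components of $\{R\ge2R_0\}$. On the $j$-th end we use the coordinate $x'=\lambda y'$. There $r=|x'|$, $D_t$ is the time derivative at fixed $x'$, and $\Phi_u$ is the graph of
\[
h_j=\lambda\psi_j(x'/\lambda)+\sigma_ju.
\]
When working on one end, we drop $j$ and reflect if necessary so that $\sigma_j=1$. With $\partial=(D_t,\partial_{x'})$, we then have
\begin{equation}\label{eq:graph}
\cF(u)=\cB(h):=B^{\alpha\beta}(\partial h)\partial_\alpha\partial_\beta h,\qquad B^{\alpha\beta}(0)\partial_\alpha\partial_\beta=\Box:=-D_t^2+\Delta_{x'}.
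\end{equation}
The matrix $B$ is smooth. For a timelike graph it is a positive multiple of the inverse of the induced metric.

\begin{theorem}\label{thm:approx}
There are $T>0$, $R_1\ge2R_0$ and a smooth function $u^{\app}$ on $\{t>0,\ t+r<T\}$ with the following properties.

(a) Every derivative of $\cF(u^{\app})$ with respect to $D_t$ and $\lambda^{-1}\nabla$ is $O(\mu^K)$ for every $K$.

(b) For $\kappa r\le1$ and all $i,k\ge 0$,
\[
\big|(\kappa^{-1}\partial_t)^i\nabla^k(u^{\app}/\lambda)\big|\lesssim\dot\lambda^2R^{\frac52-k}.
\]

(c) For $\kappa r\ge1$, the heights $h_j^{\app}$ and all their derivatives are $O(\mu^{1/2})$.

(d) For $R\ge R_1$, we have $h^{\app}_{j+1}-h^{\app}_j\ge\mu^{9/8}$.
\end{theorem}

We begin with the function spaces.

\begin{defi}
A smooth function $f$, defined for small $t+r$, belongs to $S^{\beta,\gamma}$ if for every $\delta>0$ and all orders of differentiation
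\[
|D_t^i\partial_{x'}^\alpha f|\lesssim\mu^{\beta-\delta}r^{\gamma-|\alpha|}\ \text{ on the ends},\qquad|\partial_t^i\nabla^kf|\lesssim\lambda^{\beta+\gamma-\delta}\ \text{ on the core}.
\]
We identify functions which agree for small $t+r$, and put $S^{\beta,\infty}=\bigcap_\gamma S^{\beta,\gamma}$.
\end{defi}

Where $t+r$ is bounded below, so are $\mu$ and $r$. The size of the domain therefore plays no role. We shall use the following facts.
\begin{itemize}
\item For $\kappa r\le2$ we have $\mu\simeq\lambda$, and the definition is equivalent there to $|\partial_t^i\nabla^kf|\lesssim\lambda^{\beta+\gamma-\delta}R^{\gamma-k}$.
\item For $\kappa r\ge1$ we have $r\gtrsim(t+r)^{1+\nu}$, so $r^{-1}\lesssim\mu^{-\delta}$ and the index $\gamma$ is immaterial. An element of $S^{\beta,\gamma}$ which vanishes for $\kappa r\le1$ thus lies in $S^{\beta,\infty}$.
\item We have $\mu\lesssim r$ everywhere. Hence $S^{\beta+s,\gamma-s}\subset S^{\beta,\gamma}$ and $S^{\beta,\gamma+s}\subset S^{\beta,\gamma}$ for $s\ge0$. Indices add under products, and $D_t$ preserves each class.
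\item Call $\varphi$ a symbol of order $\gamma$ on $\Sigma$ if $|\nabla^k\varphi|\lesssim R^{\gamma-k}$ for all $k$. Then $\lambda^pt^{-q}\varphi\in S^{p-\gamma,\gamma}$ for $p>\gamma$ and any $q$. An additional factor $\log R$ is harmless.
\end{itemize}

We also need asymptotic summation. Let $v_i\in S^{\beta_i,\gamma_i}$, where both index sequences are nondecreasing and $\beta_i+\gamma_i$ increases strictly. Then there is a function $v$ such that
\begin{equation}\label{eq:borel}
v-\sum_{i<I}v_i\in S^{\beta_I,\gamma_I}\quad\text{for every }I.
\end{equation}
Indeed, the cutoffs $\chi((t+r)/\eps)$ are bounded in $S^{0,0}$ uniformly in $\eps$. For $i>I$, each seminorm of $\chi((t+r)/\eps)v_i$ in $S^{\beta_I,\gamma_I}$ therefore tends to zero with $\eps$. We take $v=\sum\chi((t+r)/\eps_i)v_i$, with $\eps_i\to0$ sufficiently fast.

The linearized mean curvature of $\Sigma$ in the direction $vN$ is $\cL v:=L(\theta v)$. Our model operator is
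\[
\cP=\lambda^{-2}\cL-D_t^2:\ S^{\beta,\gamma}\to S^{\beta,\gamma-2}.
\]
On the ends, $\nabla\psi\in S^{1,-1}$, so that
\begin{equation}\label{eq:flat}
\cP-\Box:\ S^{\beta,\gamma}\to S^{\beta+1,\gamma-3}.
\end{equation}

\begin{lemma}\label{lem:lin}
If $u\in S^{1,2}$ and $v\in S^{\beta,\gamma}$ with $\beta\ge1$, $\gamma\ge2$, then
\[
\cF(u+v)-\cF(u)-\cP v\in S^{\beta+1,\gamma-2}.
\]
\end{lemma}
\begin{proof}
The functions $u+sv$, $0\le s\le1$, are bounded in $S^{1,2}$. It is thus enough to show that $(\cF'(u)-\cP)v\in S^{\beta+1,\gamma-2}$, uniformly for bounded $u$.

On an end, \eqref{eq:graph} gives
\[
\cF'(u)v=B(\partial h)\,\partial^2v+B'(\partial h)\,\partial^2h\,\partial v.
\]
Put $h^0=\lambda\psi(x'/\lambda)$. We have
\[
\partial h-(0,\partial_{x'}h^0)\in S^{1,0},\qquad\partial^2h-\partial_{x'}^2h^0\in S^{1,-1},\qquad\partial^2_{x'}h^0\in S^{1,-2}.
\]
Up to an acceptable error, we may therefore replace $h$ by $h^0$ in the coefficients and discard its time derivatives. The terms with no time derivative of $v$ then add up to $\lambda^{-2}\cL v$. The others add up to
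\[
-D_t^2v+S^{1,-1}S^{\beta,\gamma-1}+S^{1,-2}S^{\beta,\gamma},
\]
as required.

On the core, put $\bar u=u/\lambda$. By scaling, $\lambda\cF(u)$ is a smooth function of $y$, $\dot\lambda$, $\lambda\ddot\lambda$, and the derivatives of $\bar u$ of order at most two with respect to $\lambda\partial_t$ and $\nabla$. If $\dot\lambda$, $\lambda\ddot\lambda$ and the time derivatives are set to zero, it is the mean curvature of $\{y+\bar uN\}$. All arguments other than $y$ are $O(\lambda^{1-\delta})$, and each $\lambda\partial_t$ gains a factor $\lambda^{1-\delta}$. Hence $\cF'(u)v-\lambda^{-2}\cL v$ and its derivatives are $O(\lambda^{\beta+\gamma-1-\delta})$. The term $D_t^2v$ is smaller.
\end{proof}

Let $H^k_\gamma$ be the space on $\Sigma$ with squared norm $\sum_{i\le k}\int|\nabla^i\varphi|^2R^{2i-2\gamma-n}$. By Sobolev embedding on dyadic annuli, the elements of $\bigcap_kH^k_\gamma$ are symbols of order $\gamma$.

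\begin{lemma}\label{lem:ell}
Let $\gamma\ge\frac32$ be a half-odd integer. On $G$-invariant functions, $\cL$ has a linear right inverse $\mathcal G_\gamma$ which is bounded from $H^k_{\gamma-2}$ to $H^{k+2}_\gamma$ for every $k$.
\end{lemma}
\begin{proof}
On each end $L$ is asymptotic to the Euclidean Laplacian, whose indicial roots are integers. By the theorem of Lockhart and McOwen \cite{LM}, $L:H^2_\gamma\to H^0_{\gamma-2}$ is Fredholm for $\gamma\notin\mathbb Z$. Its range is the annihilator of the solutions of $Lz=0$ in $H^0_{2-n-\gamma}$. By elliptic estimates, such a solution is $O(R^{\frac12-n})$. Its $G$-average therefore vanishes, by Definition~\ref{defi:adm}(ii). Thus every $G$-invariant function lies in the range. Choose a bounded right inverse on these functions, average it over $G$, and divide by $\theta$. The bounds for $k>0$ follow from elliptic regularity.
\end{proof}

All functions constructed in the rest of this section are $G$-invariant.

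\subsection{The first correction}

For $u=0$ we have $H=0$, $V=\dot\lambda\,y\cdot\bn$, and $\partial_t^\perp=\partial_t-\kappa\nabla_{y^\top}$, where $y^\top$ is the tangential part of $y$. Hence
\begin{equation}\label{eq:F0}
\cF(0)=-\ddot\lambda f_1-\kappa\dot\lambda f_2,\qquad f_1=y\cdot\bn,\quad f_2=-\nabla_{y^\top}f_1.
\end{equation}
On an end, put $\psi^0=a\log R+c$. Modulo symbols of order $-1$, we have $f_1=\psi^0-a$ and $f_2=-a$.

We now write down the free wave which drives the collapse. Let
\[
\Gamma(s,\rho)=\lambda(s)\Big(a\log\frac\rho{\lambda(s)}+c\Big)\ \text{ for }s>0,\qquad\Gamma(s,\rho)=0\ \text{ for }s\le0.
\]
Denote by $\vartheta$ the angle between $\omega\in S^{n-1}$ and $x'$, and by $\avg$ the mean over $\omega$. Define
\begin{equation}\label{eq:hstar}
h^*(t,x')=\avg\,\Gamma\big(t+r\cos\vartheta,\,4r\sin^2\vartheta\big).
\end{equation}
Then $\Box h^*=0$ for $r>0$. If $a=0$, this is a superposition of plane waves. If $n=2$, there is also a term of Poisson's classical form
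\[
I=\int_0^\pi g(t+r\cos\vartheta)\log(r\sin^2\vartheta)\,d\vartheta.
\]
For this term, an integration by parts gives
\[
r\Box I=\int_0^\pi\big[\partial_\vartheta(g'\sin\vartheta)\log(r\sin^2\vartheta)+2g'\cos\vartheta\big]\,d\vartheta=0.
\]

Expand $\Gamma$ in its first argument around $t$. The terms of odd order have mean zero. For $n=2$, the means of $\log(4\sin^2\vartheta)$ and $\cos^2\vartheta\log(4\sin^2\vartheta)$ are $0$ and $-\frac12$. We obtain
\begin{equation}\label{eq:taylor}
h^*=\lambda\psi^0+\lambda^2(\ddot\lambda W_1+\kappa\dot\lambda W_2)+h^{(4)},
\end{equation}
where
\[
W_1=\frac{R^2}{2n}(\psi^0-2a),\qquad W_2=-\frac{aR^2}{2n}.
\]
Note that $\Delta_{y'}W_1=\psi^0-a$ and $\Delta_{y'}W_2=-a$. We have $|\partial_s^i\Gamma|\lesssim\lambda(s)^{1-\delta}(1+|\log\rho|)$, and $s\le t+r$ in \eqref{eq:hstar}. The integral form of the Taylor remainder therefore gives $\zeta h^{(4)}\in S^{1,4}$.

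The functions $f_i-\cL(\zeta W_i)$ are symbols of order $-1$. By Lemma~\ref{lem:ell}, there are symbols $U_i$ of order $\frac32$ with $\cL(\zeta W_i+U_i)=f_i$. The first correction is
\begin{equation}\label{eq:u1}
u_1=\lambda^2\ddot\lambda\,(\zeta W_1+U_1)+\lambda^2\kappa\dot\lambda\,(\zeta W_2+U_2)+\zeta h^{(4)}.
\end{equation}
The terms containing $U_i$ belong to $S^{\frac32,\frac32}$, and $u_1\in S^{1,2}$.

\subsection{The error left by the first correction}

We claim that
\begin{equation}\label{eq:e1}
\cF(u_1)\in S^{\frac32,\frac12}.
\end{equation}
By Lemma~\ref{lem:lin}, \eqref{eq:F0} and the choice of the $U_i$,
\[
\cF(u_1)=\lambda^{-2}\cL(\zeta h^{(4)})-D_t^2u_1+S^{2,0}.
\]
The first two terms lie in $S^{1,2}$, which suffices on the core. On an end,
\[
D_t^2(\lambda\psi^0)=\ddot\lambda(\psi^0-a)-a\kappa\dot\lambda=\Delta_{x'}\big[\lambda^2(\ddot\lambda W_1+\kappa\dot\lambda W_2)\big].
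\]
Since $\psi^0$ is harmonic, $\Box h^*=0$ gives $\Delta_{x'}h^{(4)}=D_t^2(h^*-\lambda\psi^0)$. What is left of the two terms is
\[
(\cP-\Box)h^{(4)}-D_t^2\big[\lambda^2(\ddot\lambda U_1+\kappa\dot\lambda U_2)\big]\in S^{2,1}+S^{\frac32,\frac32}.
\]
This proves \eqref{eq:e1}.

\subsection{The higher corrections}

\begin{lemma}\label{lem:step}
For $\beta\ge\frac32$ and $G$-invariant $f\in S^{\beta,\frac12}$, there is a $G$-invariant $v\in S^{\beta,\frac52}$ with $\cP v-f\in S^{\beta+\frac12,\frac12}$.
\end{lemma}
\begin{proof}
{\bf Step 1:} {\it elliptic corrections.} Let $\tilde f\in S^{\beta,\gamma-2}$, where $\gamma\ge\frac52$ is a half-odd integer. Set
\[
\tilde v=\chi(\kappa r)\,\lambda^2\,\mathcal G_\gamma\big[\chi(\kappa r)\tilde f\big].
\]
The function in brackets is supported in $R\le2/\dot\lambda$. Passing from its symbol bounds to $H^k_{\gamma-2}$ norms costs only a factor $|\log\lambda|^{1/2}$. Since $\mathcal G_\gamma$ commutes with $\partial_t$, we get $\tilde v\in S^{\beta,\gamma}$. The difference $\lambda^{-2}\cL\tilde v-\tilde f$ vanishes for $\kappa r\le1$, and so lies in $S^{\beta,\infty}$. Hence $\cP\tilde v-\tilde f\in S^{\beta,\gamma}$.

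We iterate this with $\gamma=\frac52,\frac92,\dots$ and sum by \eqref{eq:borel}. This yields $v'\in S^{\beta,\frac52}$ with
\[
f':=f-\cP v'\in S^{\beta,\infty}.
\]

{\bf Step 2:} {\it wave corrections.} On each graph, regard $F=\zeta f'$ as a function of $(t,x')$, extended by zero near the axis. All derivatives of $F$ are $O(\lambda(t+|x'|)^{\beta-\delta})$. In particular $F$ is smooth up to $t=0$. Solve $\Box k=F$ with zero data at $t=0$.

The classical representation formulas bound $|k(t,x')|$ by finitely many spatial derivatives of $F$ on the backward light cone of $(t,x')$. On this cone, $t+|x'|$ is largest at the vertex. So $k$ and its spatial derivatives are $O(\lambda(t+|x'|)^{\beta-\delta})$. By the equation and integration in time, the same is true for all derivatives.

We next remove the jet of $k$ on the axis. Let $b_0(t)$, $b_1(t)$, $b_2(t)$ be the value, the gradient and the trace-free Hessian of $k(t,\cdot)$ at $x'=0$, extended by zero to $t\le0$. Let $\mathcal I$ denote integration from $0$. Put
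\[
g(s,\omega)=b_0(s)+n\,(\mathcal Ib_1)(s)\cdot\omega+\tfrac{n(n+2)}2(\mathcal I^2b_2)(s)(\omega,\omega),
\]
\[
k_0(t,x')=\avg\,g(t+x'\cdot\omega,\omega).
\]
This is a free wave which obeys the same bounds as $k$. The second and fourth moments of $\omega$ show that it has the same value, gradient and trace-free Hessian on the axis. The Laplacians also agree there, both being $\ddot b_0$. Thus $k-k_0$ vanishes to third order on the axis, and $v''=\zeta(k-k_0)\in S^{\beta,3}$.

On the ends, $\cP v''-f'=(\cP-\Box)v''\in S^{\beta+1,0}$ by \eqref{eq:flat}. On the core, $\cP v''-f'$ and its derivatives are $O(\lambda^{\beta+1-\delta})$. As $S^{\beta+1,0}\subset S^{\beta+\frac12,\frac12}$, we may take $v=v'+v''$.
\end{proof}

Starting from \eqref{eq:e1}, Lemmas~\ref{lem:step} and \ref{lem:lin} produce functions $u_i$ with
\[
\cF(u_i)\in S^{1+\frac i2,\frac12},\qquad u_{i+1}-u_i\in S^{1+\frac i2,\frac52}.
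\]
By \eqref{eq:borel}, there is a function $u^{\app}$ with $u^{\app}-u_i\in S^{1+\frac i2,\frac52}$ for all $i\ge1$. Lemma~\ref{lem:lin} gives $\cF(u^{\app})\in S^{\beta,\frac12}$ for every $\beta$, which implies part (a) of Theorem~\ref{thm:approx}.

Part (b) is clear for the first two terms of \eqref{eq:u1}. The rest of $u^{\app}$ lies in $S^{1,\frac52}$, and contributes $O(\lambda^{\frac52-\delta}R^{\frac52-k})$. Part (c) holds because $h_j^{\app}\in S^{1,0}$.

\subsection{Separation of the sheets}

It remains to prove (d). By \eqref{eq:taylor} and \eqref{eq:u1},
\begin{equation}\label{eq:leading}
h_j^{\app}=h_j^*+O(\lambda/R)+O(\mu^{4/3}),
\end{equation}
where $h_j^*$ is \eqref{eq:hstar} with parameters $(a_j,c_j)$. The difference $h^*=h^*_{j+1}-h_j^*$ is again of the form \eqref{eq:hstar}. Its parameters satisfy either $a>0$ and $n=2$, or $a=0$ and $c>0$. Write $s=t+r\cos\vartheta$.

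If $\kappa r\le1$, then $\lambda(s)\simeq\lambda\simeq\mu$. When $a>0$, it follows that $h^*\ge\lambda(C^{-1}\log R-C)$. When $a=0$, it follows that $h^*\gtrsim\lambda$. In both cases $h^*\gtrsim\lambda$ for large $R$, and this dominates the errors in \eqref{eq:leading}.

Suppose that $\kappa r\ge1$, so that $r\gtrsim\mu^\delta$. The errors in \eqref{eq:leading} are then $O(\mu^{4/3})$. On the set where $\sin^2\vartheta\ge\mu^{1/2}$, the bound $\lambda(s)\le\mu$ shows that the integrand in \eqref{eq:hstar} is $\gtrsim\lambda(s)$. The complementary set contributes at least $-C\mu^{5/4}|\log\mu|$. For $\vartheta\le(t+r)^{1+\nu}$ we have $\lambda(s)\gtrsim\mu$. Hence
\[
h^*\ge C^{-1}\mu\,(t+r)^{(1+\nu)(n-1)}-C\mu^{5/4}|\log\mu|\ge2\mu^{9/8}
\]
for small $t+r$. This completes the proof of Theorem~\ref{thm:approx}.

\section{Interlude: the spectrum of the Jacobi operator}

We have $|A|\lesssim R^{-2}$. Hardy's inequality on the ends, in its logarithmic form if $n=2$, gives a compact smooth domain $\Sigma_0\subset\Sigma$ such that
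\[
\int_\Sigma\big(|\nabla w|^2-|A|^2w^2\big)\ge\frac12\int_{\Sigma_0}|\nabla w|^2-C\int_{\Sigma_0}w^2.
\]
Therefore the negative spectrum of $-L$ consists of finitely many eigenvalues $-\omega_1^2,\dots,-\omega_d^2$, with $\omega_i>0$. The eigenfunctions decay exponentially, together with their derivatives.

From now on, $\Sigma$ carries the metric $\bar g=\lambda^2g_\Sigma$. We denote by $\D$, $dS$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ its connection, volume element, $L^2$ product and $L^2$ norm. The symbol $|A|$ keeps its meaning with respect to $g_\Sigma$. Let $\varphi_i=\lambda^{-n/2}\bar\varphi_i(y)$ be orthonormal eigenfunctions. Put $\alpha_i=\langle w,\varphi_i\rangle$ and
\[
q(w)=\int\big(|\D w|^2-\lambda^{-2}|A|^2w^2\big)\,dS,\qquad q_+(w)=q(w)+\lambda^{-2}\sum_i\omega_i^2\alpha_i^2\ge0.
\]
Because of zero modes and resonances, $q_+$ does not control $\|\D w\|$. The next lemma is a substitute. Let $0<\eps<\frac12$ and
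\[
\phi=\min\{\eps,\kappa r\}.
\]

\begin{lemma}\label{lem:coerc}
With a constant independent of $\eps$ and $t$,
\[
\|\phi\,\D w\|^2\lesssim\eps^2\big(q_+(w)+\lambda^{-2}|\alpha|^2\big)+\kappa^2\|w\|^2.
\]
\end{lemma}
\begin{proof}
Let $\eta=\min\{\frac\pi2,\kappa r/\eps\}$. Then $\eps\sin\eta\simeq\phi$ and $|\D\eta|\lesssim\kappa/\eps$. We use the localization identity
\[
q(w)=q(w\sin\eta)+q(w\cos\eta)-\|w\,\D\eta\|^2.
\]
Since $\eta\lambda^{-1}|A|\lesssim\kappa/\eps$,
\[
q(w\sin\eta)\ge\tfrac12\|\sin\eta\,\D w\|^2-C\eps^{-2}\kappa^2\|w\|^2.
\]
Since $\|\eta\varphi_i\|\lesssim\kappa\lambda/\eps$, we have $\langle w\cos\eta,\varphi_i\rangle=\alpha_i+O(\kappa\lambda\eps^{-1}\|w\|)$. The inequality $q_+(w\cos\eta)\ge0$ then gives
\[
q(w\cos\eta)\ge-C\lambda^{-2}|\alpha|^2-C\eps^{-2}\kappa^2\|w\|^2.
\]
Combine the three relations and multiply by $\eps^2$.
\end{proof}

\section{Construction of the exact membrane}

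We first solve \eqref{eq:main} in the region $r\le3t$. Define $u^a$, for small $t$ and on all of $\Sigma$, by keeping $u^{\app}$ for $r\le6t$ and replacing each height by $\chi(r/6t)h_j^{\app}$. Let $g$, $\cA$, $\cH^a$ be the induced Lorentzian metric, the second fundamental form and the mean curvature of $\Phi_{u^a}$. The last two are taken with respect to the unit normal
\[
\mathfrak n=(1-V^2)^{-\frac12}(V,\bn_t).
\]
In general, the Lorentzian mean curvature of $\Phi_u$ is $\cH(u)=(1-V^2)^{-\frac32}\cF(u)$.

For $r\le12t$, $\mu$ is bounded by a positive power of $\lambda$. By Theorem~\ref{thm:approx}(a), the function
\[
e=\chi(r/3t)\,\cH^a
\]
and all its derivatives are therefore $O(\lambda^K)$ for every $K$. Let $\theta^a$ be the Minkowski product of $(0,N)$ and $\mathfrak n$. We shall solve
\begin{equation}\label{eq:goal}
\cH(u^a+w/\theta^a)=\cH^a-e,
\end{equation}
whose right side vanishes for $r\le3t$.

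The variation field $(0,N)w/\theta^a$ has normal component $w$. Let $wZ$ be its tangential component. By the formula for the variation of the mean curvature, \eqref{eq:goal} reads
\begin{equation}\label{eq:w}
\Box_gw+Pw=f:=-e-\mathcal N(w),\qquad P=|\cA|_g^2+Z\cH^a.
\end{equation}
Here $\mathcal N$ vanishes quadratically at $w=0$. It is affine in the second derivatives of $w$, and smooth in $w$ and its first derivatives. As long as $w/\lambda$, $D_tw$ and $\D w$ are small, each derivative of its coefficients is bounded by a negative power of $\lambda$, uniformly on $\Sigma$.

\subsection{The linearized operator}

We use a time derivative which follows the scaling near the neck and is static far from it:
\[
X=D_t+\kappa\,\chi(\kappa r/\eps)\,Y.
\]
Thus $X=\partial_t$ for $\kappa r\le\eps$, and $|X-D_t|_{\bar g}\lesssim\phi$. If $\Lie_X$ denotes the Lie derivative of spatial tensors, then
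\begin{equation}\label{eq:Lie}
\Lie_X\bar g=2\kappa\bar g\ \text{ for }\kappa r\le\eps,\qquad|\Lie_X\bar g|\lesssim\kappa\ \text{ everywhere}.
\end{equation}
Write the volume element of $g$ as $\mathsf m\,dt\,dS$. Define coefficients $\mathsf a,\mathsf b,\mathsf c,\mathsf d$ by
\begin{align*}
\mathsf m\big(g^{-1}(dw,dw)-Pw^2\big)=&-\mathsf a(Xw)^2+2Xw\ \mathsf b\cdot\D w+|\D w|^2+\mathsf c(\D w,\D w)\\
&-(\lambda^{-2}|A|^2+\mathsf d)w^2.
\end{align*}

\begin{lemma}\label{lem:coeff}
For $t$ small depending on $\eps$, and with constants independent of $\eps$,
\[
|\mathsf m-1|+|\mathsf a-1|+|\mathsf b|\lesssim\phi,\qquad|\mathsf c|\lesssim\phi^2,\qquad|\mathsf d|\lesssim\kappa^2.
\]
The same bounds hold after applying $\kappa^{-1}\Lie_X$, and $|\D\mathsf a|+|\D\mathsf b|+|\D\mathsf c|\lesssim\kappa$. Every higher derivative of the coefficients is bounded by a negative power of $\lambda$.
\end{lemma}
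\begin{proof}
For $\kappa r\ge1$ we have $X=D_t$ and $\phi=\eps$. By Theorem~\ref{thm:approx}(c), $g$ and $\bar g$ differ there from the flat metrics in the coordinates $(t,x')$ by $O(\lambda^{c})$, for some $c>0$, together with all derivatives. The same bound holds for $P$ and $\lambda^{-2}|A|^2$. This settles that region.

Let $\xi=\kappa r=\dot\lambda R\le1$. Write $\Phi=\Phi_{u^a}$ and $\bar u=u^a/\lambda$. Let $e_i$ be an orthonormal frame for $g_\Sigma$, and put $\bar e_i=\lambda^{-1}e_i$. As vectors in $\R^{n+1}$, $y-Y=O(\log(1+R))$. Theorem~\ref{thm:approx}(b) gives
\begin{align*}
D_t\Phi&=\big(1,\dot\lambda(y-Y)+D_t(u^aN)\big)=\big(1,O(\xi R^{-\frac12})\big),\\
\bar e_i\Phi&=\big(0,e_i+\nabla_{e_i}(\bar uN)\big)=\big(0,e_i+O(\xi^2R^{-\frac12})\big).
\end{align*}
For small $t$, we have $\xi R^{-\frac12}\le\phi$ and $\xi^2R^{-\frac12}\le\phi^2$, because $R$ is large where $\xi\ge\eps$. Thus, in the frame $(D_t,\bar e_i)$, the mixed entries of $g$ are $O(\phi)$. The other entries differ from those of the Minkowski metric by $O(\phi^2)$. The same is true for $g^{-1}$, and $\mathsf m=1+O(\phi^2)$. Since $|X-D_t|\lesssim\phi$, the bounds on $\mathsf a,\mathsf b,\mathsf c$ follow.

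Differentiating $\Phi$ once more, we find
\[
\cA(\bar e_i,\bar e_j)=\lambda^{-1}\big(A_{ij}+O(\dot\lambda^2R^{\frac12})\big),\qquad|\cA(D_t,\bar e_i)|+|\cA(D_t,D_t)|\lesssim\kappa.
\]
As $|A|\lesssim R^{-2}$ and $\dot\lambda R\le 1$, this gives $\mathsf m|\cA|_g^2=\lambda^{-2}|A|^2+O(\kappa^2)$. The term $Z\cH^a$ is $O(\lambda^K)$ for every $K$.

All the bounds just used, including those for the cutoff in $X$, are preserved by $\kappa^{-1}\partial_t$ and by $R\nabla$. The statements about derivatives follow, since $\phi/r\le\kappa$.
\end{proof}

Put $\Pi=\mathsf aXw-\mathsf b\cdot\D w$. In divergence form, \eqref{eq:w} is
\begin{equation}\label{eq:div}
\Lie_X(\Pi\,dS)=\Big[\operatorname{div}_{\bar g}\big(\D w+\mathsf c\,\D w+\mathsf b\,Xw\big)+(\lambda^{-2}|A|^2+\mathsf d)w-\mathsf mf\Big]dS.
\end{equation}

\subsection{The bootstrap assumptions}

Fix a small $T_1>0$. By a diagonal argument, there is a continuous nonincreasing function $K(t)$, with $1\le K(t)\le1/t$ and $K(t)\to\infty$ as $t\to0$, which grows so slowly that $\|\D^ke(t)\|\lesssim_k\lambda^{2K(t)}$ for each $k$. Set
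\[
\Theta(t)=\exp\Big(-\int_t^{T_1}K\kappa\,ds\Big)\ge\lambda(t)^{K(t)}.
\]
Then $\|\D^ke\|\lesssim_k\Theta^2$. For each $C$, the function $\lambda^{-C}\Theta$ is increasing near $t=0$, and tends to zero as $t\to0$. Since $K$ and $\kappa$ are nonincreasing,
\begin{equation}\label{eq:int}
\int_0^t\kappa\Theta^2\,ds\le\frac{\Theta^2(t)}{K(t)},\qquad\int_0^t\Theta\,ds\le\frac{\Theta(t)}{K(t)\kappa(t)}.
\end{equation}
We use the norms
\[
\|w\|_{-1}=\|w\|,\qquad\|w\|_k=\|w\|+\sum_{i\le k}\big(\|\D^iXw\|+\|\D^{i+1}w\|\big).
\]

\begin{prop}\label{prop:key}
There are $\eps,t_0>0$ and constants $C_k$ such that, for each $t_1\in(0,t_0)$, equation \eqref{eq:w} has a smooth solution on $[t_1,t_0]$ with
\begin{equation}\label{eq:high}
\|w(t)\|_k\le C_k\lambda^{-C_k}\Theta(t)\quad\text{for all }k.
\end{equation}
\end{prop}

The proof occupies this subsection and the next three. We choose $\eps$ small first, and then $t_0$ small depending on $\eps$. Introduce
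\[
p_i=\langle\Pi,\varphi_i\rangle,\qquad\alpha_i^\pm=p_i\pm\omega_i\lambda^{-1}\alpha_i.
\]
For $z\in\R^d$ with $|z|\le\sqrt\eps\,\Theta(t_1)$, prescribe at $t=t_1$ the data
\[
w=\tfrac12\sum z_i\lambda\omega_i^{-1}\varphi_i,\qquad\Pi=\tfrac12\sum z_i\varphi_i.
\]
Then $\alpha^+(t_1)=z$, $\alpha^-(t_1)=0$ and $q_+(w(t_1))=0$.

We use the standard local theory for quasilinear wave equations, see \cite[Section 6.4]{Ho}. There is a smooth local solution, depending continuously on $z$. It can be continued as long as $w$ stays small in $C^2$ at scale $\lambda$. Let $k_0=n+3$. Let $[t_1,t^*]\subset[t_1,t_0]$ be the largest interval on which
\begin{equation}\label{eq:B}
\|Xw\|^2+q_+(w)\le\Theta^2,\quad\kappa\|w\|\le\eps\Theta,\quad|\alpha^-|\le\sqrt\eps\,\Theta,\quad\|w\|_{k_0}\le\Theta^{\frac34},
\end{equation}
and
\begin{equation}\label{eq:B+}
|\alpha^+|\le\sqrt\eps\,\Theta.
\end{equation}
The inequalities \eqref{eq:B} are strict at $t_1$. We show that they stay strict on $[t_1,t^*]$.

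By Sobolev embedding, $w$ and its derivatives up to order two are $O(\lambda^{-C}\Theta^{3/4})$. For $X^2w$ this follows from the equation. Together with Lemma~\ref{lem:coerc}, we obtain
\begin{equation}\label{eq:cons}
\lambda^{-1}|\alpha|\lesssim\sqrt\eps\,\Theta,\qquad\|\phi\,\D w\|\lesssim\eps\Theta,\qquad\|f\|\le\Theta^{\frac54},
\end{equation}
with constants independent of $\eps$.

\subsection{The lowest order estimates}

Consider the energy
\[
E=q(w)+\int\big(\mathsf a(Xw)^2+\mathsf c(\D w,\D w)-\mathsf dw^2\big)\,dS.
\]
By Lemma~\ref{lem:coeff} and \eqref{eq:cons},
\begin{equation}\label{eq:Ecomp}
\big|E-\|Xw\|^2-q_+(w)\big|\lesssim\eps\Theta^2,\qquad |E(t_1)|\lesssim\eps\Theta^2(t_1).
\end{equation}
Take local coordinates in which $X$ is the time derivative. Let $\hat a,\hat b,\hat c,\hat U$ be the coordinate densities of $\mathsf a$, $\mathsf b$, $\bar g^{-1}+\mathsf c$ and $\lambda^{-2}|A|^2+\mathsf d$. Multiplying \eqref{eq:div} by $2Xw$ and integrating gives
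\begin{align*}
\dot E=&\int\big[-(X\hat a)(Xw)^2+2(X\hat b^i)\,Xw\,\partial_iw+(X\hat c^{ij})\,\partial_iw\,\partial_jw-(X\hat U)w^2\big]\\
&-2\langle\mathsf mf,Xw\rangle.
\end{align*}
The only large coefficients come from $\bar g^{-1}$ and $\lambda^{-2}|A|^2$. For $\kappa r\le\eps$, both densities are $\lambda^{n-2}$ times an expression independent of $t$. Their contribution there is exactly $(n-2)\kappa$ times the integrand of $q(w)$. For $\kappa r\ge\eps$, we have $\phi=\eps$, while $\lambda^{-2}|A|^2$ and its derivative by $\kappa^{-1}X$ are $O(\kappa^2)$. Using \eqref{eq:Lie} and Lemma~\ref{lem:coeff}, we conclude that
\[
\dot E=(n-2)\kappa\,q(w)+O\Big(\kappa\big(\|Xw\|^2+\eps^{-2}\|\phi\,\D w\|^2+\kappa^2\|w\|^2\big)+\|f\|\|Xw\|\Big).
\]
Hence $|\dot E|\lesssim\kappa\Theta^2$. By \eqref{eq:int} and \eqref{eq:Ecomp},
\[
\|Xw\|^2+q_+(w)\lesssim\big(\eps+K(t)^{-1}\big)\Theta^2.
\]
This improves the first bound in \eqref{eq:B}.

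Next, $\frac d{dt}\|w\|\le\|Xw\|+C\kappa\|w\|\lesssim\Theta$, and $\|w(t_1)\|\lesssim\lambda(t_1)\Theta(t_1)$. By \eqref{eq:int},
\[
\kappa\|w\|\lesssim\big(\dot\lambda(t)+K(t)^{-1}\big)\Theta.
\]
This improves the second bound.

We turn to the unstable modes. Their exponential decay gives $\|X\varphi_i\|+\|\phi\,\D\varphi_i\|\lesssim\kappa$. Differentiating $\alpha_i$ and using the definition of $\Pi$,
\[
\dot\alpha_i=p_i+O\big(\eps\|Xw\|+\|\phi\,\D w\|+\kappa\|w\|\big)=p_i+O(\eps\Theta).
\]
Testing \eqref{eq:div} against $\varphi_i$,
\[
\dot p_i=\omega_i^2\lambda^{-2}\alpha_i+O\Big(\kappa\big(\|Xw\|+\|\phi\,\D w\|+\kappa\|w\|\big)+\|f\|\Big)=\omega_i^2\lambda^{-2}\alpha_i+O(\kappa\Theta).
\]
Since $\kappa|\alpha|\lesssim\eps\Theta$ and $\kappa\lambda\le\eps$, it follows that
\[
\dot\alpha_i^\pm=\pm\omega_i\lambda^{-1}\alpha_i^\pm+O(\eps\lambda^{-1}\Theta),
\]
with a constant independent of $\eps$. Moreover, $\lambda\dot\Theta/\Theta=K\dot\lambda\to0$ as $t\to0$. Consequently,
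\begin{equation}\label{eq:trans}
\pm\frac d{dt}\frac{|\alpha^\pm|^2}{\Theta^2}>0\qquad\text{whenever }|\alpha^\pm|=\sqrt\eps\,\Theta.
\end{equation}
With the lower sign, this shows that the third bound in \eqref{eq:B} stays strict.

\subsection{The higher order estimates}

Expand \eqref{eq:div}, including the second order part of $\mathcal N$, and solve for $X^2w$:
\[
X^2w=2\tilde{\mathsf b}\cdot\D Xw+\tilde{\mathsf c}\cdot\D^2w+F.
\]
The tensors $\tilde{\mathsf b}$ and $\tilde{\mathsf c}$ differ from $\mathsf b/\mathsf a$ and $(\bar g^{-1}+\mathsf c)/\mathsf a$ by smooth functions of $(w,Xw,\D w)$ which vanish at the origin. The term $F$ consists of a multiple of $e$, terms linear in $(Xw,\D w)$ with coefficients $O(\kappa)$, a term $O(\lambda^{-2})w$, and terms which are at least quadratic in $(w,Xw,\D w)$. By \eqref{eq:Lie}, Lemma~\ref{lem:coeff} and \eqref{eq:B}, $\tilde{\mathsf c}$ is comparable to $\bar g^{-1}$. The derivatives of $\tilde{\mathsf b}$ and $\tilde{\mathsf c}$ by $\D$ and $\Lie_X$ are $O(\kappa)$. For $k\ge0$ put
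\[
E_k=\int\Big(|\D^kXw|^2+\tilde{\mathsf c}^{ij}\,\D_i\D^kw\cdot\D_j\D^kw\Big)\,dS.
\]
We differentiate $E_k$ in time and use $\D^k$ of the equation. After integration by parts, the terms with $k+2$ derivatives of $w$ cancel. There remain three kinds of terms.
\begin{itemize}
\item Linear terms with $k+1$ derivatives. These arise when exactly one derivative falls on $\tilde{\mathsf b}$, $\tilde{\mathsf c}$ or $\bar g$, or else from the first order part of $F$. Their coefficients are $O(\kappa)$. The commutators $[\D,\D]$ and $[\Lie_X,\D]$ have order zero, so they do not contribute at this level.
\item Linear terms with fewer derivatives. These are bounded in $L^2$ by $C_k\lambda^{-C_k}\|w\|_{k-1}$.
\item The source and the nonlinear terms. By the Moser product and commutator inequalities, these are bounded in $L^2$ by $C_k\lambda^{-C_k}(\Theta^2+\|w\|_{k_0}\|w\|_k)$. Note that $\lambda^{-C_k}\|w\|_{k_0}\lesssim_k1$ by \eqref{eq:B}.
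\end{itemize}
Hence, with new constants,
\[
\dot E_k\le C_k\kappa E_k+C_k\lambda^{-C_k}\big(\|w\|_{k-1}^2+\Theta^2\big).
\]
The Gronwall factor between times $s\le t$ is $(\lambda(t)/\lambda(s))^{C_k}$. For each $C$, we have $\lambda^{-C}(s)\Theta(s)\lesssim_C\lambda^{-C}(t)\Theta(t)$. The data at $t_1$ satisfy \eqref{eq:high}, and $\|w\|_{-1}\le\Theta$. Induction on $k$ now gives \eqref{eq:high} on $[t_1,t^*]$, with constants independent of $t_1$, $t_0$ and $z$. The case $k=k_0$ improves the last bound in \eqref{eq:B} when $t_0$ is small.

\subsection{The choice of the unstable components}

Suppose that $t^*(z)<t_0$ for every $z$. The bounds \eqref{eq:B} are strict, so equality holds in \eqref{eq:B+} at $t^*(z)$. By \eqref{eq:trans}, $t^*$ is continuous in $z$, and it equals $t_1$ on the boundary of the ball $|z|\le\sqrt\eps\,\Theta(t_1)$. The map
\[
z\longmapsto\frac{\Theta(t_1)}{\Theta(t^*(z))}\,\alpha^+(t^*(z))
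\]
is then a continuous retraction of this ball onto its boundary, which is impossible. Thus $t^*(z)=t_0$ for some $z$, and Proposition~\ref{prop:key} is proved.

Let $t_1\to0$. Higher time derivatives are controlled through the equation. By the Arzel\`a--Ascoli theorem, we obtain a smooth solution $w$ of \eqref{eq:goal} on $(0,t_0]$ which satisfies \eqref{eq:high}. Hence $u=u^{\app}+w/\theta^a$ solves $\cF(u)=0$ for $r\le3t$. In this region, $u-u^{\app}$ and all its derivatives are $O(\mu^K)$ for every $K$.

\subsection{Extension beyond the light cone}

Let $h_j$ be the heights of the solution just found. Decrease $T$ if necessary, and let $t_*\le\min\{t_0,T/12\}$. For $0<t\le t_*$ and $x'\in\R^n$, with $r=|x'|$, put
\begin{align*}
\hat h_j&=h_j^{\app}+\chi(2r/3t)\,(h_j-h_j^{\app}),\\
h_j^\flat&=\big(1-\chi(4r/t)\big)\Big[\chi(4r/T)\,\hat h_j+\big(1-\chi(4r/T)\big)\,j\lambda(T)\Big].
\end{align*}
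By Theorem~\ref{thm:approx}(c), $h_j^\flat$ is smooth up to $t=0$. It has small gradient if $T$ and $t_*$ are small, and it is constant for $r\ge T/2$. Moreover,
\[
\cB(h_j^\flat)=F_j^{\rm in}+F_j^{\rm out}.
\]
Here $F_j^{\rm in}$ is supported in $r\le t/2$. The function $F_j^{\rm out}$ is supported in $3t/2\le r\le T/2$, and is $O(\mu^K)$ for every $K$.

Solve $\cB(h_j^\sharp)=F_j^{\rm in}$ backwards in time, with the Cauchy data of $h_j^\flat$ at $t_*$. The data and the source are bounded in every $C^k$, uniformly in $t_*$. For small $t_*$, the solution therefore exists and is smooth on $[0,t_*]$, with uniform bounds. It is constant for $r\ge T$. The difference $k_j=h_j^\sharp-h_j^\flat$ is $O(t_*)$, as are its first derivatives.

The function $k_j$ has zero data at $t_*$. It solves a linear wave equation with bounded smooth coefficients, principal part $B(\partial h_j^\sharp)$, and source $-F_j^{\rm out}$. Causal curves of the induced metric are causal in Minkowski space, so the propagation speed in $x'$ is at most one. For $\rho\ge0$, we may thus apply the energy estimate in the region $\{r\le t+\rho\}$. On the part of this region where $F_j^{\rm out}\ne0$, we have $t+r\le5\rho$. Hence
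\[
\|k_j(t)\|_{L^2(r\le t+\rho)}\lesssim_K\lambda(5\rho)^K\quad\text{for every }K.
\]
Taking $\rho=0$ gives $k_j=0$ for $r\le t$. At a given point $(t,x')$, take $\rho=2(t+r)$ and interpolate with the Lipschitz bound on $k_j$. Since $\lambda(10(t+r))$ is a positive power of $\mu$, we get $k_j=O(\mu^K)$ for every $K$, uniformly in $t_*$.

Define $M_t$ by $\Phi_u$ for $r\le t$, and by the graphs of the $h_j^\sharp$ for $r\ge t/2$. The two definitions agree on the overlap. They give a smooth solution of \eqref{eq:main} with $|V|\le\frac12$.

We check embeddedness. For $R\le2R_1$, the hypersurface $\lambda^{-1}M_t$ is $C^1$-close to a compact part of $\Sigma$, so it is embedded. For $R\ge R_1$, it consists of $\ell$ graphs. There is $T'>0$, independent of $t_*$, such that consecutive graphs are at least $\frac12\mu^{9/8}$ apart when $t+r\le T'$. This follows from Theorem~\ref{thm:approx}(d) and the bounds on $u-u^{\app}$ and $k_j$. For $t+r\ge T'$ and small $t_*$, the differences $h^\flat_{j+1}-h^\flat_j$ have a positive lower bound independent of $t_*$, while $k_j=O(t_*)$. This proves part (a) of Theorem~\ref{thm:main}.

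Part (b) follows from Theorem~\ref{thm:approx}(b). The functions $h_j^\sharp$ are smooth up to $t=0$ and vanish in the cone $r\le t/4$. They therefore vanish to infinite order at $(0,0)$. Together with the lower bound on the separation, this gives (c), with limit graphs $h_j^\sharp(0,\cdot)$. Together with Theorem~\ref{thm:approx}(c), it gives (d). The proof of Theorem~\ref{thm:main} is complete.

\subsection{The examples}

We now prove Corollary~\ref{cor:examples}. The catenoid satisfies Definition~\ref{defi:adm}(i) with $\ell=2$. Take $G=O(n)$. The invariant Jacobi fields solve a second order ordinary differential equation, and are spanned by $\bn\cdot e_{n+1}$ and $y\cdot\bn$. The first is odd and the second is even under the reflection which exchanges the ends. Neither tends to zero at infinity. So no nonzero combination decays at both ends, and (ii) holds.

The Costa--Hoffman--Meeks surface of genus $m\ge1$ is embedded, with three ends for which $a_1<a_2=0<a_3$, see \cite{HM}. It is invariant under the dihedral group $G$ generated by the reflections in $m+1$ vertical planes. By the theorems of Nayatani \cite{Na} for $m\le37$ and Morabito \cite{Mo} for all $m$, its bounded Jacobi fields are spanned by $\bn_1$, $\bn_2$, $\bn_3$ and $y_1\bn_2-y_2\bn_1$, where $\bn_i=\bn\cdot e_i$. The only $G$-invariant ones are the multiples of $\bn_3$, and $\bn_3$ tends to $\pm1$ at the ends. Thus (ii) holds.

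Finally, take the solution associated with the catenoid in $\R^3$. Outside a fixed ball it consists of two static planes. Far from this ball, close the upper plane by a fixed smooth cap above it, and the lower plane by a fixed smooth cap below it. Give both caps zero initial velocity. The resulting surface is an embedded sphere. The caps evolve smoothly and stay embedded for a time which does not depend on $t_*$. Restrict the solution to a shorter interval $(0,t_*]$ if necessary, and attach the caps at its right endpoint. By finite speed of propagation, the two evolutions fit together. Theorem~\ref{thm:main}(c) shows that the limit at $t=0$ consists of two smooth spheres which meet only at the origin.

\end{document}
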